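\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\RR{\mathbb R}
\def\SS{\mathbb S}
\def\ZZ{\mathbb Z}
\def\QQ{\mathbb Q}
\def\TT{\mathbb T}
\def\eps{\varepsilon}
\def\pa{\partial}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cC{\mathcal C}
\def\cN{\mathcal N}
\def\cO{\mathcal O}
\def\cP{\mathcal P}
\def\cT{\mathcal T}
\def\cX{\mathcal X}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\newcommand{\step}[1]{\medskip\noindent{\em #1}}

\title[Energy transfer for Schr\"odinger-Poisson on the sphere]{Transfer of energy to high frequencies for the Schr\"odinger-Poisson system on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

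\begin{document}

\begin{abstract}
We prove that the Schr\"odinger-Poisson system on the unit sphere of $\RR^3$ transfers energy to high frequencies. For every $s>1$, there are smooth solutions which start arbitrarily small in $H^s$ and become arbitrarily large in $H^s$. For large $s$ the growth can be polynomial in time, even from data which are small in $H^{(1+\theta)s}$, with an absolute constant $\theta>0$. The first result carries over to the three dimensional system strongly confined near the sphere. The proofs use very weak modes whose only role is to modify, through the Coulomb interaction, the frequencies of the modes which exchange energy.
\end{abstract}

\maketitle

\section{Introduction and main results}

Denote by $\SS^2$ the unit sphere of $\RR^3$, by $d\sigma$ its area element and by $\Delta_\sigma$ its Laplace-Beltrami operator. A surface density $f$ creates on the sphere the Coulomb potential
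\begin{equation}\label{G}
G(f)(x)=\frac1{4\pi}\int_{\SS^2}\frac{f(y)}{|x-y|}\,d\sigma(y)=(1-4\Delta_\sigma)^{-1/2}f(x).
\end{equation}
The subject of this paper is the long time behavior of the Schr\"odinger-Poisson system
\begin{equation}\label{sp}
i\pa_tu+\Delta_\sigma u=G(|u|^2)u .
\end{equation}
G\'erard and M\'ehats \cite{GM} derived \eqref{sp} from a confined three dimensional model. Following the program of Burq, G\'erard and Tzvetkov \cite{BGT}, they proved that it is globally well-posed in $H^s(\SS^2)$ for $s\ge1$, with conservation of the mass and of the energy. These two laws bound the $H^1$ norm for all time, and say nothing about higher norms.

Whether higher norms can grow is a central question for Schr\"odinger equations on compact manifolds, raised by Bourgain \cite{Bo00}. For the cubic equation on $\TT^2$, Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} constructed solutions which go from arbitrarily small to arbitrarily large in $H^s$, $s>1$; see \cite{GHP} for other nonlinearities. Guardia and Kaloshin \cite{GK} obtained growth by a factor $K$ in a time polynomial in $K$, for data which are small in $L^2$ but not in $H^s$. Unbounded orbits exist for the Szeg\H{o} equation \cite{GG} and on $\RR\times\TT^2$ \cite{HPTV}, and Chen \cite{Chen} has recently constructed infinite cascades on $\TT^2$. All these works take place in flat geometry. To our knowledge, no such growth has been proved for a nonlinear Schr\"odinger equation on the sphere.

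Our first result is the analogue of \cite{CKSTT} for \eqref{sp}, in the whole range above the energy.

\begin{theorem}\label{thm1}
Let $s>1$, $\delta>0$ and $K>0$. There exist a smooth solution $u$ of \eqref{sp} and a time $T>0$ such that
$$\|u(0)\|_{H^s}\le\delta,\qquad \|u(T)\|_{H^s}\ge K .$$
\end{theorem}

Our second result is quantitative. For large $s$ the growth is polynomial, and it cannot be prevented by assuming that the data are small in a much stronger norm.

\begin{theorem}\label{thm2}
There exist $\theta>0$ and $s_0>1$ such that, for every $s\ge s_0$, one can find smooth solutions $u_n$ of \eqref{sp} and times $T_n\to+\infty$ with
$$\|u_n(0)\|_{H^{(1+\theta)s}}\to0,\qquad \|u_n(T_n)\|_{H^s}\ge T_n^{\,\theta}.$$
\end{theorem}

For linear equations with a smooth bounded time dependent potential, Sobolev norms grow more slowly than any power of $t$, on tori \cite{Bo99} and on spheres \cite{De}. By Theorem \ref{thm2}, no such bound holds for \eqref{sp} uniformly with respect to small data, even with a loss of $\theta s$ derivatives.

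Our third result concerns the model from which \eqref{sp} is derived,
\begin{equation}\label{3d}
i\pa_tu^h=-\Delta u^h+\frac1{h^2}V_{\rm c}\Big(\frac{|x|-1}h\Big)u^h+\Big(\frac1{4\pi|x|}*|u^h|^2\Big)u^h,\qquad x\in\RR^3 .
\end{equation}
As in \cite{GM}, the potential $V_{\rm c}$ is smooth, $V_{\rm c}(z)\ge C|z|^\alpha$ with $C>0$ and $\alpha>2$, and $|V_{\rm c}^{(k)}|\le C_kV_{\rm c}$ for all $k$.

\begin{corollary}\label{cor}
Let $s>1$, $\delta>0$ and $K>0$. There exists $T>0$ such that, for all small $h$, \eqref{3d} has a finite energy solution with
$$\|(1-\Delta_\sigma)^{s/2}u^h(0)\|_{L^2(\RR^3)}\le\delta,\qquad \|(1-\Delta_\sigma)^{s/2}u^h(T)\|_{L^2(\RR^3)}\ge K .$$
\end{corollary}

These statements concern families of solutions. We do not prove that a single orbit of \eqref{sp} is unbounded.

Let us describe the method. As in \cite{CKSTT}, we follow an orbit of a finite dimensional resonant system. We use zonal harmonics of frequency about $N$. After a gauge transformation, the coefficients which exchange energy between them are of order $1/N$, whereas those which only shift their frequencies are of order $(\log N)/N$. An exchange is therefore detuned almost as soon as it starts. We remove this obstruction with two devices.

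First, the Coulomb interaction between two \emph{consecutive} zonal harmonics is of order $1$. A mode of negligible mass placed next to an active mode thus shifts its frequency by a prescribed amount. Using amplitudes as frequency parameters is classical in KAM theory \cite{KP}; here the modes which provide the parameters are invisible in every Sobolev norm. They also detune the instabilities of the resonant system.

Second, weak pairs of modes which are nearly resonant with two active modes create an effective quartic interaction, as in a Feshbach resonance. We use it to cancel the logarithmic terms.

Section \ref{s2} contains the reduction to a finite dimensional system. Theorem \ref{thm1} and Corollary \ref{cor} are proved in Section \ref{s3}, and Theorem \ref{thm2} in Section \ref{s4}. An arithmetic lemma is proved in the appendix.

\section{Reduction to a finite dimensional system}\label{s2}

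The main result of this section is Proposition \ref{red}. It realizes a finite resonant system, with freely chosen initial frequencies, inside the flow of \eqref{sp}.

\subsection{Estimating the interaction coefficients}

We use the probability measure $d\sigma/4\pi$, and we index zonal harmonics by positive \emph{odd} integers. With $P_k$ the Legendre polynomials, the functions $Z_n=\sqrt n\,P_{(n-1)/2}(x_3)$ are orthonormal, and
$$-\Delta_\sigma Z_n=\lambda_nZ_n,\qquad \lambda_n=\frac{n^2-1}4\in\ZZ,\qquad G(Z_n)=\frac{Z_n}n .$$
For $u=\sum u_nZ_n$ we take $\|u\|_{H^s}^2=\sum n^{2s}|u_n|^2$. By rotation invariance and uniqueness, zonal data give zonal solutions, which satisfy
$$i\dot u_d=\lambda_du_d+\sum_{a,b,c}K(a,c;b,d)\,u_a\bar u_cu_b,\qquad K(a,c;b,d)=\int G(Z_aZ_c)Z_bZ_d .$$

Write $\int Z_aZ_bZ_\ell=\sqrt{ab\ell}\;T(a,b,\ell)$. The number $T(a,b,\ell)$ vanishes unless $\ell$ is \emph{admissible}, which means $|a-b|<\ell<a+b$ and $a+b+\ell\equiv3\pmod 4$. In that case, let $a',b',\ell'$ be the three degrees and $2j=a'+b'+\ell'$. Adams' formula \cite{Ad} reads
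\begin{equation}\label{adams}
T(a,b,\ell)=\frac{A(j-a')A(j-b')A(j-\ell')}{(2j+1)A(j)},\qquad A(k)=4^{-k}\binom{2k}k .
\end{equation}
Since $A(k)\asymp(1+k)^{-1/2}$, for admissible $\ell$ we have
\begin{equation}\label{T}
T(a,b,\ell)\asymp\big((a+b)^2-\ell^2\big)^{-1/2}\big(\ell^2-(a-b)^2\big)^{-1/2}.
\end{equation}
Moreover,
\begin{equation}\label{K}
K(a,c;b,d)=\sqrt{abcd}\,\sum_\ell T(a,c,\ell)T(b,d,\ell),\qquad \sum_\ell\ell\,T(a,b,\ell)=1,
\end{equation}
where the second identity is the expansion of $Z_aZ_b$ evaluated at the pole.

A \emph{resonance} is a relation $a^2+b^2=c^2+d^2$. It is \emph{trivial} if $\{a,b\}=\{c,d\}$; otherwise these two pairs are disjoint. Repeated entries within a pair are allowed. The resonant part of the nonlinearity is the gradient $\pa/\pa\bar u$ of
\begin{equation}\label{Hres}
\frac12\sum_{a,b}\Gamma_{ab}|u_a|^2|u_b|^2+\sum2\,g(a,b;c,d)\Re(u_au_b\bar u_c\bar u_d).
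\end{equation}
The second sum runs over the nontrivial resonances, each counted once, and
$$\Gamma_{ab}=K(a,a;b,b)+\mathbf 1_{a\ne b}K(a,b;a,b),\qquad g(a,b;c,d)=K(a,c;b,d)+K(a,d;b,c).$$
The last expression is to be halved if $a=b$ or $c=d$.

\begin{lemma}\label{coef}
Let $m$ and $M$ be the smallest and the largest of the indices involved, and let $\rho=1+\max(|a-c|,|b-d|)$.

\noindent(i) We have $\|Z_a\|_{L^4}^4\le C\log2a$ and $0\le K(a,c;b,d)\le C\rho^{-1}\log2M$.

\noindent(ii) If $a^2+b^2=c^2+d^2$ and $a+c\equiv b+d\pmod4$, then $K(a,c;b,d)\ge C^{-1}(m/M)^3\rho^{-1}$.

\noindent(iii) There is a constant $\gamma$ such that $|K(a,a;b,b)-\gamma|\le Cm^{-1}\log2M$.
\end{lemma}

\begin{proof}
By \eqref{T}, $\|Z_a^2\|_{L^2}^2\le C\sum_{\ell<2a}a^2\ell^{-1}(4a^2-\ell^2)^{-1}\le C\log2a$. By Cauchy-Schwarz, the terms $\ell\ge\ell_0$ contribute to $K(a,c;b,d)$ at most
\begin{equation}\label{tail}
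\ell_0^{-1}\|Z_aZ_c\|_{L^2}\|Z_bZ_d\|_{L^2}\le C\ell_0^{-1}\log2M .
\end{equation}
Only the terms $\ell\ge\rho$ occur, which gives (i).

For (ii), assume that $a+c\le b+d$. The resonance gives $|a-c|\ge|b-d|$, so $\ell=\rho,\rho+4,\dots,a+c-1$ are admissible for both pairs. For these values, the two factors $T$ in \eqref{K} are at least $(CM\ell)^{-1}$, and $\sum\ell^{-2}\ge m/(C\rho M)$.

For (iii), let $a\le b$ and $\gamma=\sum_{k\ge0}A(k)^4$. Formula \eqref{adams} and the relation $A(k+1)/A(k)=1-(2k+2)^{-1}$ give
$$nT(n,n,4k+1)=A(k)^2\big(1+O(k/n)\big)\qquad\text{for }k\le n/8 .$$
Hence the terms $\ell=4k+1$, $k\le a/8$, contribute $\gamma+O(a^{-1}\log2a)$. The other terms are bounded by \eqref{tail}.
\end{proof}

\subsection{Approximation by a system with free frequencies}

The active modes will be multiples $qA$ of a large prime $q$, and the tuning modes will be their neighbors $qA+2$. The next lemma, proved in the appendix, says that the tuning modes can be kept away from resonances.

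\begin{lemma}\label{prime}
Let $0<\varkappa\le1/100$. There are infinitely many primes $q\equiv3\pmod4$ such that the sets $\Lambda=\{qA:\ A\text{ odd},\ 1\le A\le2q^\varkappa\}$ and $\Lambda^+=\Lambda+2$ have the following properties.

\noindent(a) If three entries of a nontrivial resonance belong to $\Lambda\cup\Lambda^+$, these three entries belong to $\Lambda$.

\noindent(b) If $a^2+b^2=x^2+y^2$ is a nontrivial resonance with $a\in\Lambda^+$ and $b\in\Lambda\cup\Lambda^+$, then $\max(|x-a|,|y-b|)\ge q^{3/5}$.
\end{lemma}

A finite set $\cB$ of positive odd integers is called \emph{closed} if every resonance with three entries in $\cB$ has its fourth entry in $\cB$. Given $\cB$ and $q$, we set
$$\kappa_{AB}=q(\Gamma_{qA,qB}-\gamma),\qquad \cX(c)=\sum2q\,g(qA,qB;qC,qD)\Re(c_Ac_B\bar c_C\bar c_D),$$
where the sum runs over the nontrivial resonances of $\cB$. By Lemma \ref{coef}, all these coefficients are $O(\log q)$ if $\cB\subset[1,q]$.

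\begin{proposition}\label{red}
Let $0<\nu\le1/2$. There exist $\varkappa\in(0,1/100]$ and infinitely many primes $q$ with the following property. Let $\cB\subset[1,q^\varkappa]$ be closed. Let $c_A^0\in\mathbb C$ and $\omega_A^0\in\RR$, $A\in\cB$, have moduli at most $q^\varkappa$, and let $0<\eps\le q^{-1-\nu}$. Then there are numbers $e_A\in[0,q^{-2/5}]$ and $C^1$ functions $c_A$ on $[0,q^\varkappa]$ such that the solution of \eqref{sp} with
\begin{equation}\label{data}
u(0)=\eps\sum_{A\in\cB}\big(c_A^0Z_{qA}+e_AZ_{qA+2}\big)
\end{equation}
satisfies, for $0\le\tau\le q^\varkappa$,
\begin{gather}
|c_A(0)-c_A^0|+\Big||c_A(\tau)|-\eps^{-1}|u_{qA}(q\tau/\eps^2)|\Big|\le q^{-2/5},\label{red1}\\
\Big|i\dot c_A-\omega_Ac_A-\frac{\pa\cX}{\pa\bar c_A}(c)\Big|\le q^{-2/5},\qquad \omega_A:=\omega_A^0+\sum_{B\in\cB}\kappa_{AB}\big(|c_B|^2-|c_B^0|^2\big).\label{red2}
\end{gather}
\end{proposition}

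\begin{proof}
We take $q$ large, as in Lemma \ref{prime}. We write $O^*(X)$ for $O(q^{C\varkappa}X)$, where the exponent $C$ is absolute; $\varkappa$ is then chosen small in terms of $\nu$. Set
$$\cP=q\cB,\qquad \cT=q\cB+2,\qquad \cO=\cP\cup\cT,\qquad D=q^{1/10}.$$

\step{Step 1. Choice of the tuning modes.}
Consider the matrix $(\Gamma_{qA,qB+2}-\gamma)_{A,B\in\cB}$. By Lemma \ref{coef}, its diagonal entries lie between $C^{-1}$ and $C\log q$, and its other entries are $O(q^{-1}\log q)$. The linear system
\begin{equation}\label{tune}
\sum_Bq(\Gamma_{qA,qB+2}-\gamma)\,e_B^2=D+\omega_A^0-\sum_B\kappa_{AB}|c_B^0|^2,\qquad A\in\cB,
\end{equation}
has right-hand side $D+O^*(1)$. It therefore has a positive solution, with $e_A\le Cq^{-9/20}$. The conservation laws give, for all $t$,
$$\|u(t)\|_{L^2}=O^*(\eps),\qquad \|u(t)\|_{H^1}=O^*(q\eps).$$

\step{Step 2. Removal of the nonresonant terms.}
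Let $\Pi$ be the projector on the modes $n\le q^7$, and set $w=\Pi u$, $f=e^{-it\Delta_\sigma}w$ and $\cN(u)=G(|u|^2)u$. The Hardy-Littlewood-Sobolev and H\"older inequalities give
\begin{align*}
\|G(f_1\bar f_2)f_3\|_{L^2}&\le C\|f_1\|_{L^4}\|f_2\|_{L^2}\|f_3\|_{L^4},\\
\|G(f_1\bar f_2)\|_{L^\infty}&\le C\|f_1\|_{L^6}\|f_2\|_{L^6}.
\end{align*}
Hence $\|\cN(u)-\cN(w)\|_{L^2}\le Cq^{-7}\|u\|_{H^1}^3$. Thus, in $L^2$,
$$i\pa_tf=\sum_{k\in\ZZ}e^{-ikt}\cN_k(f)+O^*(q^{-4}\eps^3),$$
where $\cN_k$ collects the terms with $a,b,c,d\le q^7$ and $\lambda_a+\lambda_b-\lambda_c-\lambda_d=k$.

The coefficients of $\cN_k$ are $O(\log q)$, and an integer smaller than $q^{15}$ is a sum of two squares in $O(q^\varkappa)$ ways. Grouping the terms according to the value of $a^2+b^2$ and using Cauchy-Schwarz, we see that the trilinear map $\cN_k$ has norm $O^*(1)$ on $L^2$, uniformly in $k$. It vanishes for $|k|>q^{14}$. Therefore
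$$v:=f-\sum_{k\ne0}k^{-1}e^{-ikt}\cN_k(f)=f+O^*(\eps^3).$$

Set $V(\tau)=\eps^{-1}v(q\tau/\eps^2)$. Write $V=V^\cO+r$, where $V^\cO$ is the part supported in $\cO$, and let $R=\|r\|_{L^2}$. We work on the maximal interval $[0,\tau^*]\subset[0,q^\varkappa]$ on which
\begin{equation}\label{boot}
R\le q^{-1-\nu},\qquad \big||V_{qA+2}|-e_A\big|\le q^{-1}\quad(A\in\cB).
\end{equation}
On this interval, the part of $w$ outside $\cO$ is at most $\eps/q$ in $L^2$ and $O^*(q\eps)$ in $H^1$. By the Gagliardo-Nirenberg inequality it is $O^*(\eps)$ in $L^4$. The same bound holds for the part inside $\cO$, by Lemma \ref{coef}(i). Hence $\|\pa_tf\|_{L^2}=O^*(\eps^3)$, and $i\pa_tv=\cN_0(v)+O^*(\eps^5+q^{-4}\eps^3)$. In the new variables,
\begin{equation}\label{V}
i\dot V=q\,\cN_0(V)+O^*(q^{-1-2\nu}).
\end{equation}

\step{Step 3. The occupied modes.}
By Lemma \ref{prime}(a) and the closedness of $\cB$, a nontrivial resonance with three entries in $\cO$ has all its entries in $\cP$. So $\cN_0(V^\cO)$ is supported in $\cO$, and for $n\in\cO$ the component $\cN_0(V)_n$ contains no term linear in $r$. The terms of higher order in $r$ contribute $O^*(qR^2)=O^*(q^{-1-2\nu})$ to \eqref{V}.

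The modes of $\cT$ appear in $\cN_0(V^\cO)$ only through trivial resonances, which preserve their moduli. This gives
\begin{equation}\label{tunerconst}
\big||V_{qA+2}|-e_A\big|=O^*(q^{-1-2\nu}).
\end{equation}
Let $\varpi=q\gamma\|V^\cO\|_{L^2}^2$ and
$$c_A(\tau)=V_{qA}(\tau)\exp\Big(i\int_0^\tau(\varpi+D)\Big).$$
By \eqref{Hres}, \eqref{tune} and \eqref{boot}, these functions satisfy \eqref{red1}, and also \eqref{red2} with an error $O^*(q^{-9/20})$. In particular,
\begin{equation}\label{Va}
i\dot V_a=(\varpi+D)V_a+O^*(1),\qquad a\in\cP .
\end{equation}

\step{Step 4. The remainder.}
In $\langle\cN_0(V),r\rangle$, there is no term linear in $r$. The quadratic terms which contain one factor $r$ and one factor $\bar r$ form a real Hermitian form. Hence
\begin{equation}\label{R}
\frac d{d\tau}R^2=2\Im S+O^*\big(qR^3+q^{-1-2\nu}R\big),\qquad S=q\sum K(a,x;b,y)V_aV_b\bar r_x\bar r_y ,
\end{equation}
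where the sum runs over the resonances $a^2+b^2=x^2+y^2$ with $a,b\in\cO$ and $x,y\notin\cO$. For given $a$ and $b$, each of the indices $x$, $y$ determines the other.

By Lemmas \ref{prime}(b) and \ref{coef}(i), the terms of $S$ in which $a$ or $b$ belongs to $\cT$ add up to
$$O^*(q\cdot q^{-3/5}q^{-9/20}R^2)=O^*(q^{-1/20}R^2).$$
Let $S_\cP$ be the sum of the other terms. In these terms $q$ divides $x^2+y^2$. Since $q\equiv3\pmod4$, it divides $x$ and $y$, so $x,y\in\Lambda\setminus\cP$. The coefficients $qK$ are then $O(\log q)$, and $S_\cP=O^*(R^2)$.

Consider the equation of a mode $x\in\Lambda\setminus\cP$. By Lemma \ref{prime}(a), a nontrivial resonance containing $x$ and two entries of $\cO$ consists of multiples of $q$, so its coefficient is $O^*(1/q)$. Moreover, $\Gamma_{xa}=\gamma+O^*(1/q)$ for all $a\in\cO$. Since $qR^2\le R$, we get
$$i\dot r_x=\varpi r_x+O^*(R+q^{-1-2\nu}).$$
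Together with \eqref{Va}, this gives $\dot S_\cP=-2iDS_\cP+O^*(R^2+q^{-1-2\nu}R)$. The quantity $\widetilde R^2=R^2-D^{-1}\Re S_\cP$ is comparable to $R^2$, and \eqref{R} yields
$$\frac d{d\tau}\widetilde R^2=O^*\big((q^{-1/20}+q^{-\nu})R^2+q^{-1-2\nu}R\big).$$
As $R(0)=O^*(\eps^2)$, the Gronwall lemma gives $R=O^*(q^{-1-2\nu})$ on $[0,\tau^*]$. This bound and \eqref{tunerconst} improve \eqref{boot}, so $\tau^*=q^\varkappa$.
\end{proof}

\section{Growth in $H^s$ for every $s>1$}\label{s3}

This section is devoted to Theorem \ref{thm1}. Mass will be carried along frequencies $m_0<\dots<m_J$ by the resonances
\begin{equation}\label{ladder}
m_j^2+p_j^2=m_{j+1}^2+p_j'^{\,2},\qquad 0\le j<J,
\end{equation}
where $m_0=1$ and $p_j,p_j'\le2$, while $m_J$ is of order $\sqrt J$. The square of the $H^s$ norm will go from the order $J$ to the order $J^s$.

\subsection{The limit system}

Consider the real system
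\begin{equation}\label{toy}
\begin{gathered}
\dot x_j=g_{j-1}y_{j-1}y'_{j-1}x_{j-1}-g_jy_jy_j'x_{j+1}\qquad(0\le j\le J),\\
\dot y_j=-g_jx_jx_{j+1}y_j',\qquad \dot y_j'=g_jx_jx_{j+1}y_j\qquad(0\le j<J),
\end{gathered}
\end{equation}
where $g_{-1}=g_J=0$. The initial data are $x_0=y_j=y_j'=1$ and $x_1=\dots=x_J=0$. The quantities $\sum x_j^2$ and $y_j^2+y_j'^2$ are conserved.

\begin{lemma}\label{toylemma}
Given $J\ge0$ and $C_0\ge1$, there exist $\rho_0,\dots,\rho_{J-1}>0$ such that $x_J(1)>1/2$ whenever $\rho_j/C_0\le g_j\le C_0\rho_j$ for all $j$.
\end{lemma}

\begin{proof}
If $J\ge1$, the equations imply $x_0=y_0$ and $\dot x_0=-g_0y_0'x_1x_0$. In particular $x_0>0$, which is also true for $J=0$.

We argue by induction, the case $J=0$ being trivial. Choose $\rho_1,\dots,\rho_{J-1}$ for the system formed by the indices $j\ge1$, started from $x_1=1$, and call its solution the reference solution. By the first remark and compactness, its first component is at least some $c>0$ on $[0,1]$, uniformly in $g_1,\dots,g_{J-1}$.

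In the full system, the same variables obey the same equations, with the additional term $g_0x_0^2y_0'$ in $\dot x_1$. As $g_0\to\infty$, in the time variable $g_0\tau$, the solution converges to the one given by
$$x_0^2=1-x_1^2,\qquad \dot x_1=(1-x_1^2)\sqrt{1+x_1^2},$$
with the variables other than $x_0,x_1,y_0,y_0'$ frozen. Hence, given $\eta>0$, for large $g_0$ there is a time of order $1/g_0$ at which $x_0\le\eta$ and the variables of index $j\ge1$ are $\eta$-close to the reference data.

Afterwards, as long as $x_1\ge c/2$, we have $\frac d{d\tau}x_0^2\le-c\,g_0x_0^2y_0'$, with $y_0'\ge1$. So the additional term has integral at most $\eta^2/c$. For small $\eta$, the Gronwall lemma keeps the solution close to the reference solution up to time $1$. It remains to take $\rho_0$ large.
\end{proof}

The coupling constants are determined by the frequencies, in the following way. Let $a\in[1,2\sqrt{J+1}]$, $b\in[1,2]$, $d>0$ and $c^2=a^2+b^2-d^2$. Suppose that $Na,Nb,Nc,Nd$ are odd integers, congruent modulo $4$. There are $d_J>0$ and $C_J$ such that, for $d\le d_J$,
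\begin{equation}\label{gsize}
C_J^{-1}\sqrt d\le N\,g(Na,Nb;Nc,Nd)\le C_J\sqrt d .
\end{equation}
Indeed, the triangle with sides $a,b,c$ is almost a right triangle. If $\ell$ is admissible for $(Nb,Nd)$, then $|\ell/N-b|<d$, so \eqref{T} gives $T(Na,Nc,\ell)\asymp N^{-2}$. By \eqref{K}, $\sum_\ell T(Nb,Nd,\ell)\asymp N^{-1}$, and hence $K(Na,Nc;Nb,Nd)\asymp\sqrt d/N$. The other term of $g$ is treated in the same way.

\subsection{Construction of the frequencies}

Let $\cA$ be a finite set of positive rational numbers, together with a list of nontrivial resonances between its elements. We call $\cA$ \emph{rigid} if, for $a,b,c\in\cA$ with $c\notin\{a,b\}$, the number $a^2+b^2-c^2$ is a square in $\QQ$ only when this follows from a listed resonance. For $t\in\QQ$, define the rotated pair
\begin{equation}\label{rot}
z=\frac{(1-t^2)a+2tb}{1+t^2},\qquad z'=\frac{(1-t^2)b-2ta}{1+t^2},\qquad z^2+z'^2=a^2+b^2 .
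\end{equation}

\begin{lemma}\label{rigid}
Let $\cA$ be rigid. Each of the following two operations gives a rigid set:

\noindent(i) adding the element $t$;

\noindent(ii) adding $z$, $z'$ and the resonance \eqref{rot}, where $\{a,b\}\subset\cA$ is not one of the pairs of a listed resonance.

\noindent This holds for a set of $t\in\QQ$ which is dense in $U\times\QQ_2$, where $U$ is the set of real $t$ for which the new elements are positive.
\end{lemma}

\begin{proof}
We use Hilbert's irreducibility theorem with weak approximation \cite[Ch.~3]{Se}: finitely many nonsquares of $\QQ(t)$ take nonsquare values simultaneously on a set which is dense in $\RR\times\QQ_2$. So it suffices to identify the expressions which are squares in $\QQ(t)$.

In case (i), the new expressions are $t^2+b^2-c^2$ with $b\ne c$, $a^2+b^2-t^2$ and $2t^2-c^2$. None of them is a square.

In case (ii), the expression $z^2+z'^2-c^2=a^2+b^2-c^2$ is a square only if $c\in\{a,b\}$, by rigidity. Every other new expression has the form $\alpha z^2+\beta$, with $\beta$ constant and $\alpha\in\{\pm1,\pm2,\pm3\}$. The rational function $z(t)$ has degree $2$ and critical values $\pm\sqrt{a^2+b^2}$. So $\alpha z^2+\beta$ has a simple zero on the projective line, unless it equals $\alpha z^2$ or $-\alpha z'^2$. It is therefore a square only if it equals $z^2$ or $z'^2$. Apart from trivial resonances, this happens only for $a_1^2+b_1^2-z^2$ and $a_1^2+b_1^2-z'^2$ with $a_1^2+b_1^2=a^2+b^2$. Then $\{a_1,b_1\}=\{a,b\}$, by rigidity.
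\end{proof}

We always take new elements in $1+4\ZZ_2$ and rotation parameters in $4\ZZ_2$, where $\ZZ_2$ denotes the $2$-adic integers. All frequencies then stay in $1+4\ZZ_2$.

\step{The principal frequencies.}
Fix $J$, and apply Lemma \ref{toylemma} with $C_0=2C_J$. Choose $\lambda>0$ such that $(2\lambda\rho_j)^2\le\min(d_J,1/2)$ for all $j$. Starting from $m_0=1$, we apply Lemma \ref{rigid} alternately to add $p_j\in(1,2)$, and a pair $(m_{j+1},p_j')$ satisfying \eqref{ladder} and
$$\lambda\rho_j<\sqrt{p_j'}<2\lambda\rho_j .$$
We obtain a rigid set $\cA_0$ whose only resonances are \eqref{ladder}, with $j/2\le m_j^2\le1+4j$.

\step{The auxiliary frequencies.}
Let $\cC=\{p_j,p_j':0\le j<J\}$. For each pair $\pi=\{a,b\}$ of elements of $\cC$, repetition allowed, we add by Lemma \ref{rigid} a rotated pair $(z_\pi,z_\pi')$, with a parameter $t_\pi^0=u_\pi/v_\pi>0$ in lowest terms.

Rigidity says that finitely many rational functions of the parameters take nonsquare values at $t^0$. Each of these values is a nonsquare in some $\QQ_p$, and this is an open condition. So there is an even integer $M_0$ such that the same values are nonsquares for $t_\pi=u_\pi/v_\pi'$, as soon as $v_\pi'\equiv v_\pi\pmod{M_0}$.

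Fix $\alpha_\pi>0$ such that the numbers $\alpha_\pi b$ and $-\alpha_\pi a$ are all distinct. For large $L$, choose $v_\pi'$ so that $t_\pi=(1+o(1))\alpha_\pi/L$. We obtain a rigid set $\cA\supset\cA_0$ with the following properties, where the constants do not depend on $L$:
\begin{itemize}
\item its only nontrivial resonances are \eqref{ladder} and $a^2+b^2=z_\pi^2+z_\pi'^2$;
\item $|z_\pi-a|+|z_\pi'-b|\le C/L$, and distinct elements of $\cA$ are at distance at least $1/(CL)$;
\item it has a common denominator $\Omega\equiv1\pmod4$ with $\Omega\le L^C$.
\end{itemize}
The set $\cB=\Omega\cA$ is closed, and its elements are congruent to $1$ modulo $4$.

\subsection{Cancellation of the frequency shifts}

Let $\nu=\min(1/2,(s-1)/2)$, and let $\varkappa$ and $q\to\infty$ be given by Proposition \ref{red}. We take for $L$ a power of $q$, with an exponent so small that $\Omega L^{10}\le q^\varkappa$, and we set $N=q\Omega$. In this subsection, $X\lesssim Y$ means $|X|\le(\log q)^CY$, with $C$ independent of $q$.

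We label the modes by $a\in\cA$, and we take $\tau/\Omega$ as the new time variable. This multiplies $\kappa$, $\omega^0$ and $\cX$ by $\Omega$, and the error in \eqref{red2} becomes $O(L^{-10})$. We work on the fixed time interval $[0,1/\lambda]$.

Denote by $g_j$ and $g_\pi$ the resulting coefficients of the two kinds of resonances. By \eqref{gsize}, the numbers $g_j/\lambda$ satisfy the hypothesis of Lemma \ref{toylemma}. By Lemma \ref{coef},
$$\kappa_{ab}=O(\log q)\quad(a,b\in\cA_0),\qquad \kappa_{ab}\lesssim L\quad(a,b\in\cA),\qquad L/C\le g_\pi\lesssim L .$$

\begin{proposition}\label{avg}
One can choose $c^0$ and $\omega^0$ in Proposition \ref{red} so that $|c_a^0|=1$ for $a\in\{m_0\}\cup\cC$, $c_a^0=o(1)$ for the other $a\in\cA$, and $|c_{m_J}(1/\lambda)|\ge1/3$ for large $q$.
\end{proposition}

\begin{proof}
Write $I_a=|c_a|^2$ and $I_a^0=|c_a^0|^2$. With $(\mathbf e_a)$ the canonical basis of $\RR^\cA$, set
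$$\ell_j=\mathbf e_{m_{j+1}}+\mathbf e_{p_j'}-\mathbf e_{m_j}-\mathbf e_{p_j},\qquad \ell_\pi=\mathbf e_{z_\pi}+\mathbf e_{z_\pi'}-\mathbf e_a-\mathbf e_b .$$

\step{Step 1. Choice of the parameters.}
We take $c^0_{m_0}=c^0_{p_j}=1$, $c^0_{p_j'}=-i$, and $c^0_{m_j}=0$ for $j\ge1$. Let $\Theta_{jk}=\ell_j\cdot\kappa\ell_k=O(\log q)$. Define numbers $\beta_\pi$ by the polynomial identity
$$Q(I):=\sum_{\pi=\{a,b\}}\beta_\pi I_aI_b=-\frac12\sum_{j,k}\Theta_{jk}I_{p_j}I_{p_k}-(\log q)^2\Big(\sum_{a\in\cC}I_a\Big)^2 .$$
For large $q$, all the $\beta_\pi$ are negative, and $\beta_\pi\lesssim1$. Set
$$D_1=L^{3/2},\qquad \zeta_\pi=-\frac{\beta_\pi D_1}{g_\pi^2}\lesssim L^{-1/2},\qquad c^0_{z_\pi}=\sqrt{\zeta_\pi},\qquad c^0_{z_\pi'}=0 .$$
We take $\omega^0_{z_\pi'}=D_1$, and $\omega_a^0=0$ for $a=z_\pi$, $a=m_0$ and $a\in\cC$.

On the affine space $I=I^0+\sum n_j\ell_j$, we have $I_{p_j}=1-n_j$, and $\sum_\cC I_a$ is constant. So the function
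$$\Phi(I)=\omega^0\cdot(I-I^0)+\tfrac12(I-I^0)\cdot\kappa(I-I^0)+Q(I)$$
is affine in $(n_j)$. We choose $\omega^0_{m_1},\dots,\omega^0_{m_J}\lesssim1$ successively so that it is constant:
\begin{equation}\label{flat}
\ell_j\cdot\nabla\Phi=0\quad\text{on this affine space, for all }j .
\end{equation}

\step{Step 2. The auxiliary modes remain small.}
By \eqref{red2}, $\dot I$ is a linear combination of the $\ell_j$ and $\ell_\pi$, up to the error term. Hence $\sum I_a$ is bounded, and
\begin{equation}\label{MR}
I=I^0+\sum_jn_j\ell_j+\sum_\pi I_{z_\pi'}\ell_\pi+O(L^{-9}),\qquad n_j=\sum_{i>j}I_{m_i}=O(1).
\end{equation}
Without its error term, \eqref{red2} is the Hamiltonian system of
$$E=\omega^0\cdot(I-I^0)+\tfrac12(I-I^0)\cdot\kappa(I-I^0)+\cX(c).$$
The gradient of $E$ is $O(L^2)$, so $E=O(1)$ along our solution.

Let $X=\sum_\pi I_{z_\pi'}$. We insert \eqref{MR} in $E$, and we use $\omega^0\cdot\ell_\pi=D_1$ and $I_{z_\pi}\lesssim L^{-1/2}+X$. This gives
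$$L^{3/2}X\lesssim1+LX+L\sqrt{X(L^{-1/2}+X)} .$$
Therefore
\begin{equation}\label{small}
X\lesssim L^{-3/2},\qquad c_{z_\pi}c_{z_\pi'}\lesssim L^{-1},\qquad I_{z_\pi}-\zeta_\pi\lesssim L^{-3/2}.
\end{equation}

\step{Step 3. Averaging.}
For $a\in\cA_0$, set
$$\widetilde\omega_a=\omega_a+\frac{\pa Q}{\pa I_a}=\frac{\pa\Phi}{\pa I_a},\qquad \phi_a=\int_0^\tau\widetilde\omega_a,\qquad \tilde c_a=e^{i\phi_a}c_a .$$
By \eqref{flat}, \eqref{MR} and \eqref{small}, we have $\ell_j\cdot\widetilde\omega\lesssim L^{-1/2}$. Let $F_a$ be the part of $\pa\cX/\pa\bar c_a$ which comes from the resonances \eqref{ladder}. Then
\begin{equation}\label{ctilde}
i\dot{\tilde c}_a=F_a(\tilde c)+\sum_{\pi=\{a,b\}}\big(g_\pi Y_{\pi,a}-\beta_\pi I_b\tilde c_a\big)+o(1),\qquad Y_{\pi,a}=e^{i\phi_a}\bar c_bc_{z_\pi}c_{z_\pi'} .
\end{equation}
The sum runs over the pairs which contain $a$, the pair $\{a,a\}$ being counted twice.

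Fix one term of this sum, and drop the indices of $Y$, $z$ and $z'$. By \eqref{small}, we have $Y\lesssim L^{-1}$ and $i\dot c_b-\omega_bc_b\lesssim1$. The equations of $c_z$ and $c_{z'}$ then give
$$i\dot Y-(\omega_z+\omega_{z'}-\omega_b-\widetilde\omega_a)Y-g_\pi I_b\tilde c_a(I_z+I_{z'})\lesssim L^{-1}.$$
Since $\omega_z+\omega_{z'}-\omega_b-\widetilde\omega_a-D_1\lesssim L$, we deduce from \eqref{small} that
$$i\dot Y-D_1Y-g_\pi\zeta_\pi I_b\tilde c_a\lesssim1 .$$
We multiply by $g_\pi/D_1\lesssim L^{-1/2}$, and we recall that $\beta_\pi=-g_\pi^2\zeta_\pi/D_1$. This gives
$$g_\pi Y-\beta_\pi I_b\tilde c_a=\frac{ig_\pi}{D_1}\dot Y+o(1).$$
Hence the sum in \eqref{ctilde} has a time integral which tends to $0$ uniformly, and
$$\tilde c(\tau)=c^0-i\int_0^\tau F(\tilde c)+o(1).$$
The coefficients of $F$ are bounded. By the Gronwall lemma, $\tilde c$ stays within $o(1)$ of the solution of $i\dot c=F(c)$ with data $c^0$. This solution is $(c_{m_j},c_{p_j},c_{p_j'})=(x_j,y_j,-iy_j')$, where $(x,y,y')$ solves \eqref{toy}. Lemma \ref{toylemma}, after a rescaling of time by $\lambda$, concludes the proof.
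\end{proof}

\subsection{Proof of Theorem \ref{thm1} and Corollary \ref{cor}}

We apply Propositions \ref{red} and \ref{avg} with $\eps=\eps_0N^{-s}$, where $\eps_0$ does not depend on $q$. This is allowed for large $q$, since $s>1+\nu$. Let $T=N/(\lambda\eps^2)$. The datum \eqref{data} is smooth, and the tuning and auxiliary modes contribute $o(1)$ to its $H^s$ norm. For large $q$ we thus have
$$\|u(0)\|_{H^s}\le C_s\eps_0\sqrt J,\qquad \|u(T)\|_{H^s}\ge\tfrac14\eps\,(Nm_J)^s\ge\tfrac14\eps_0(J/2)^{s/2}.$$
Take $\eps_0=\delta/(C_s\sqrt J)$, with $J$ large. Since $s>1$, Theorem \ref{thm1} follows.\qed

\medskip
To prove Corollary \ref{cor}, let $u$ be such a solution. Let $\psi^h$ be the normalized ground state of the radial part of the linear operator in \eqref{3d}, with eigenvalue $E^h=O(h^{-2})$. The data $u(0,\sigma)\psi^h(|x|)$ satisfy the assumptions of \cite[Theorem 1.5]{GM}. By that theorem,
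$$u^h(T)-e^{-iTE^h}u(T,\sigma)\psi^h(|x|)\to0\qquad\text{in }L^2(\RR^3)\text{ as }h\to0 .$$
It remains to project on the eigenspace of $\Delta_\sigma$ which contains $Z_{Nm_J}$, and to adjust $\delta$ and $K$ by constant factors.\qed

\section{Polynomial growth}\label{s4}

We now let the number of resonances \eqref{ladder} be a power of $q$. The modes $m_j$ will carry so little mass that they obey a linear equation, and no auxiliary pairs will be needed.

\subsection{A long chain of resonances}

\begin{lemma}\label{long}
For every large integer $k\equiv1\pmod4$, with $J=\lceil k^2\log k\rceil$, there is a closed set $\cB=\{m_0,\dots,m_J\}\cup\{p_j,p_j'\}_{0\le j<J}$ of distinct integers, congruent to $1$ modulo $4$, whose only nontrivial resonances are \eqref{ladder}, and such that
$$m_J\le k^{43},\qquad m_0,p_j,p_j'\le Cm_J/k,\qquad m_j\asymp m_{j+1}\asymp kp_j\asymp kp_j' .$$
\end{lemma}

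\begin{proof}
Let $M=k^{40}$ and $M_j=M(1+k^{-2})^j$, so that $M_J\asymp kM$. Choose integers $\mu_j\equiv1\pmod8$ in $[M_j,M_j+M/k^3]$, independently and uniformly at random. Set
$$m_j=k\mu_j,\qquad p_j,\ p_j'=\frac{\mu_{j+1}+\mu_j}2\pm k^2\,\frac{\mu_{j+1}-\mu_j}2 .$$
Then \eqref{ladder} and the congruences hold. The size conditions also hold, since $p_j\sim3M_j/2$ and $p_j'\sim M_j/2$.

The elements of $\cB$ are pairwise nonproportional linear forms in $\mu$. So two given elements coincide with probability $O(k^3/M)$. Let $A,B,C$ be three of these forms, with $C\ne A,B$. We claim that $F=A^2+B^2-C^2$ has rank at least $2$, unless it is a square because of \eqref{ladder}.

This is clear if $A=B$, or if $A,B,C$ are independent. Otherwise there is a relation $\alpha_1A+\alpha_2B+\alpha_3C=0$ with nonzero coefficients, and each variable which occurs does so in at least two of the forms. As each form involves one variable or two consecutive ones, $A,B,C$ are three of the four entries of a single resonance \eqref{ladder}. Now $F$ has rank at most $1$ exactly when $\alpha_1^2+\alpha_2^2=\alpha_3^2$. This holds for at most one choice of $C$ among the three forms, and \eqref{ladder} provides such a choice. The claim follows.

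Suppose that $F$ has rank at least $2$. Write $F=a\mu_i^2+2b\mu_i+c$, where $\mu_i$ is a variable which occurs in $F$. The discriminant $b^2-ac$ is a nonzero polynomial in the other variables, so it vanishes with probability $O(k^3/M)$. If it does not vanish, $X^2=F$ is a nondegenerate conic in the plane $(\mu_i,X)$. By Jarn\'\i k's theorem \cite{Ja}, such a conic has $O(S^{2/3})$ integer points in any square of side $S\ge1$, and here $S=O(k^2M)$. Hence $F$ takes a square value with probability $O(k^5M^{-1/3})$. There are at most $k^7$ triples, and $k^{12}M^{-1/3}\to0$. So a suitable choice of $\mu$ exists.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

Let $\varkappa$ and $q\to\infty$ be given by Proposition \ref{red} with $\nu=1/2$. Take $k\equiv1\pmod 4$ between $q^{\varkappa/400}$ and $2q^{\varkappa/400}$, and $\cB$ as in Lemma \ref{long}. The errors in \eqref{red1} and \eqref{red2} are smaller than $k^{-300}$. By Lemma \ref{coef}, we have $|\kappa_{AB}|\le k$, and the coefficient $g_j$ of the $j$-th resonance in $\cX$ satisfies $k^{-50}\le g_j\le k$.

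Set $b_j=\sqrt{(j+1)(J-j)}$ and $\eta=k^{-100}$. We choose $\omega^0=0$ and
$$c^0_{p_j}=c^0_{p_j'}=\sqrt{b_j/g_j}\le k^{27},\qquad c^0_{m_0}=\eta,\qquad c^0_{m_j}=0\quad(j\ge1).$$
By \eqref{red2}, the vector $\xi=(c_{m_j})_{0\le j\le J}$ satisfies
$$i\dot\xi=H(\tau)\xi+O(k^{-298}).$$
Here $H$ is the Hermitian tridiagonal matrix with diagonal entries $\omega_{m_j}$ and subdiagonal entries $g_jc_{p_j}\bar c_{p_j'}$. In particular, $|\xi|\le2\eta$ on $[0,\pi/2]$.

The quantities $|c_{p_j}|^2+\sum_{i>j}|c_{m_i}|^2$ and $|c_{p_j}|^2+|c_{p_j'}|^2$ are conserved up to the error terms. So every $|c_A|^2$ varies by $O(\eta^2)$, and $|\omega_A|\le k^4\eta^2$. It follows that $|\dot c_{p_j}|+|\dot c_{p_j'}|\le k^{32}\eta^2$, and then that
$$\|H(\tau)-H_0\|=O(k^{61}\eta^2)=o(1),$$
where $H_0$ has zero diagonal and subdiagonal entries $b_j$.

The matrix $H_0$ is twice the first component of the angular momentum in the representation of spin $J/2$. So $e^{-i\pi H_0/2}$ represents a rotation of angle $\pi$, and it exchanges the two extreme basis vectors up to a phase; this is the perfect state transfer of \cite{CDEL}. Duhamel's formula gives $|c_{m_J}(\pi/2)|\ge\eta/2$.

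Let $N=qm_J$ and $\vartheta=\varkappa/800$. For large $q$ we have $q\le N\le q^2$ and $N^\vartheta\le k\le N^{1/101}$. The datum \eqref{data} has $L^2$ norm at most $\eps N$. Its modes have index at most $N^{1-\vartheta/2}$, except for the tuning modes attached to $m_1,\dots,m_J$. To control those, we use that they are small. They have index at most $2N$ and total $L^2$ norm at most $\eps k^2q^{-2/5}\le\eps k^{-200}$, which is not enough for large $s$. We therefore use the following variant of Proposition \ref{red}, in which they are omitted.

\begin{lemma}\label{variant}
For the present choice of $\cB$, $c^0$ and $\omega^0$, Proposition \ref{red} remains valid with $e_{m_j}=0$ for all $j$, provided that the numbers $\omega^0_{m_j}$ are replaced by suitable numbers of size at most $q^{-2/5}$.
\end{lemma}

\begin{proof}
Let $\cC=\{p_j,p_j'\}$. We give tuning modes to the elements of $\cC$ only. For $A=m_j$, we replace the left-hand side of \eqref{tune} by its value $O^*(q^{-9/10})$, so that the frequency of $m_j$ contains no shift $D$, and its initial value is
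$$\sigma_j=\sum_{B\in\cB}\kappa_{m_jB}|c_B^0|^2+\sum_{B\in\cC}q(\Gamma_{qm_j,qB+2}-\gamma)e_B^2=O^*(1).$$
We solve the linear system \eqref{tune} for $A\in\cC$ only, with the following targets: the initial frequency of $p_j'$ is $D$, and that of $p_j$ is $D+\sigma_{j+1}-\sigma_j$. The dependence of $\sigma_j$ on the $e_B^2$ changes the matrix of this system by $O(\log q)$, against diagonal entries at least $q/C$. So there is again a positive solution, with $e_A\le Cq^{-9/20}$.

In Step 3 of the proof of Proposition \ref{red}, we define $c_A$ by removing from $V_{qA}$ the phase $\int\varpi$ and the phase produced by the initial frequency of $A$. These phases cancel in each resonance \eqref{ladder}, so \eqref{red1} and \eqref{red2} hold with $\omega^0=0$.

In Step 4, a term of $S_\cP$ now oscillates with frequency $2D$ if $a,b\in q\cC$, and with frequency $D$ if exactly one of $a$, $b$ belongs to $q\cC$, up to $O^*(1)$. We remove these two sums separately, as before. The remaining terms have $a,b\in\{qm_j\}$, and they add up to at most $C\log q\,(\sum_j|c_{m_j}|)^2R^2$. The bound $|\xi|\le2\eta$ follows from \eqref{red2} on $[0,\tau^*]$, so this is at most $k^{-190}R^2$. We only need the time interval $[0,\pi/2]$, on which this term is harmless in the Gronwall lemma. The rest of the proof is unchanged.
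\end{proof}

We use Lemma \ref{variant} on $[0,\pi/2]$; its proof shows that one may keep $\omega^0=0$. The analysis of $\xi$ above is unchanged, and now all the modes of the datum have index at most $CN/k\le N^{1-\vartheta/2}$. Set
$$\theta=\frac\vartheta{48},\qquad s_0=\frac{16}\vartheta,\qquad \eps=N^{-(1-\vartheta/8)s},\qquad T=\frac{\pi q}{2\eps^2}.$$
For $s\ge s_0$, we have $\eps\le q^{-3/2}$ and $q\le T\le N^{3s}$. Finally,
\begin{align*}
\|u(0)\|_{H^{(1+\theta)s}}&\le\eps N^{1+(1-\vartheta/2)(1+\theta)s}\le N^{1-\vartheta s/4}\to0,\\
\|u(T)\|_{H^s}&\ge\eps k^{-101}N^s\ge N^{\vartheta s/8-1}\ge N^{\vartheta s/16}\ge T^\theta .
\end{align*}
The proof of Theorem \ref{thm2} is complete.\qed

\appendix
\section{Proof of Lemma \ref{prime}}

There are at least $Q/(C\log Q)$ primes $q\equiv3\pmod4$ in $[Q,2Q]$. We show that $O(Q^{9/10})$ integers $q$ of this interval violate (a) or (b). Below, $A,B,C$ are odd integers of size $O(Q^\varkappa)$.

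\step{Step 1. Property (a).}
Three entries of a nontrivial resonance can be labelled $a,b,c$, with $c\notin\{a,b\}$ and $a^2+b^2-c^2=d^2$. Write
$$a=qA+2\epsilon_1,\qquad b=qB+2\epsilon_2,\qquad c=qC+2\epsilon_3,$$
where the $\epsilon_i\in\{0,1\}$ are not all zero. As a polynomial in $q$, $a^2+b^2-c^2$ has a discriminant proportional to
$$(A\epsilon_3-C\epsilon_1)^2+(B\epsilon_3-C\epsilon_2)^2-(A\epsilon_2-B\epsilon_1)^2 .$$
Up to exchanging $a$ and $b$, the triple $\epsilon$ is $(1,0,0)$, $(0,0,1)$, $(1,1,0)$, $(1,0,1)$ or $(1,1,1)$. The above expression then equals, respectively,
$$C^2-B^2,\quad A^2+B^2,\quad 2C^2-(A-B)^2,\quad (A-C)^2,\quad 2(A-C)(B-C).$$
It is nonzero in each case, because $c\notin\{a,b\}$. So $(q,d)$ lies on a nondegenerate conic, in a square of side $O(Q^{1+\varkappa})$. By Jarn\'\i k's theorem, summed over $A,B,C$, there are $O(Q^{2/3+4\varkappa})$ such values of $q$.

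\step{Step 2. Property (b).}
Write $a=qA+2$ and $b=qB+\beta$, with $\beta\in\{0,2\}$. If (b) fails, then $x=qA+u$ and $y=qB+v$, with even integers $u,v=O(Q^{3/5})$, and
$$2qj=4+\beta^2-u^2-v^2,\qquad j:=A(u-2)+B(v-\beta).$$
If $j=0$, then $u^2+v^2=4+\beta^2$. The only possibilities are $(u,v)=(2,\beta)$, or $(u,v)=(\beta,2)$ with $A=B$, and both give a trivial resonance. If $j\ne0$, then $j=O(Q^{1/5})$, and the pair $(j,u)$ determines $v$ and then $q$. Summing over $A$ and $B$, we find $O(Q^{4/5+2\varkappa})$ values of $q$. Since $\varkappa\le1/100$, the lemma follows.\qed

\end{document}
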